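\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Alb}{{\rm Alb}}
\newcommand{\alb}{{\rm alb}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Spec}{{\rm Spec\,}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\Cl}{{\rm Cl}}
\newcommand{\Div}{{\rm div}}
\newcommand{\sm}{{\rm sm}}
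\newcommand{\sing}{{\rm sing}}

\begin{document}

\title{A finiteness theorem for Suslin homology over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study zero-cycles on a smooth, not necessarily proper, variety over a $p$-adic field. We show that the kernel of the Albanese map on Suslin homology is the direct sum of a finite group and a divisible group. The projective case is a conjecture of Colliot-Th\'el\`ene. No regular model of the variety is needed, but the proof uses the recently established resolution of singularities over $\F_p$.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$ with ring of integers $A$ and residue field $k$. Let $U$ be a smooth variety over $K$. All varieties are quasi-projective.

We denote by $h_0(U)$ the Suslin homology of $U$ in degree zero \cite{SV96}. It is the group of zero-cycles modulo the images of the divisors $\Div(g)$, where $C\to U$ is a morphism from a smooth curve and $g$ is a rational function equal to $1$ at the points at infinity of $C$. For $U$ projective it is the Chow group $\CH_0(U)$.

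If $U$ is geometrically connected, it has a semi-abelian Albanese variety $\Alb_U$ \cite{Ser59}. The Albanese map induces a homomorphism on classes of degree zero \cite{SpSz03}, and we set
\[
T(U)=\ker\big(\alb\colon h_0(U)^0\to \Alb_U(K)\big).
\]
Our main theorem is the following.

\begin{thm}\label{thm.main}
Let $U$ be a smooth variety over $K$.
\begin{itemize}
\item[1)] The group $h_0(U)/n$ is finite for every $n\ge1$.
\item[2)] If $U$ is geometrically connected, then $T(U)$ is the direct sum of a finite group and a divisible group.
\end{itemize}
\end{thm}

For $U$ projective, this is the conjecture of Colliot-Th\'el\`ene \cite{CT95}. It yields the decomposition predicted by Kerz, Esnault and Wittenberg in \cite[Sec.~10]{KEW16}.

\begin{cor}\label{cor.main}
Let $X/K$ be smooth, projective and geometrically connected, and put $w=[K:\Q_p]\dim\Alb_X$. Then
\[
\CH_0(X)\cong \Z\oplus\Z_p^w\oplus(\text{finite group})\oplus(\text{divisible group}).
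\]
Moreover, $\CH_0(X)$ is generated by closed points of bounded degree.
\end{cor}

The prime-to-$p$ part of the conjecture is the subject of the work of Saito--Sato \cite{SS10}. Their approach, simplified in \cite[App.]{EW16} and \cite{KEW16}, compares one-cycles on a regular model with zero-cycles on its reduced special fiber. This comparison fails modulo $p$, already for curves. The $p$-part was known for special varieties, such as products of curves whose Jacobians have a mixture of good ordinary and split multiplicative reduction, by Raskind--Spiess \cite{RS00}. Gazaki--Rathore \cite{GR25} studied the question for Suslin homology of surfaces. For $U=\mathbb G_m^2$, and for the product of a projective curve with $\mathbb G_m$, part 2) amounts to theorems of Moore and of Saito. We use these two cases in Section~\ref{sec.char}.

\smallskip

The proof depends on the following recent result.

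\begin{thm}[{\cite[Thm.~J]{Res}}]\label{thm.res}
Every integral variety over $\F_p$ admits a proper birational morphism from a smooth one.
\end{thm}

This theorem has been released as a Lean formalization, and we follow the reference given in \cite[Introduction]{Zha26}. It enters only in Section~\ref{sec.lift}. We have not been able to avoid it in general. It is not needed if $\dim U\le2$, or if $U$ is projective and has a regular proper model; see Remark~\ref{rmk.nores}.

\smallskip

The idea for part 1) is to find a compact set of generators. Section~\ref{sec.disc} shows that the class of a point modulo $n$ is locally constant and that points close to the boundary of $U$ can be discarded. Section~\ref{sec.lift} lifts the remaining points, over all finite extensions at once, to one regular $A$-scheme, which may have large dimension and is not proper. In Section~\ref{sec.move} we write an integral point of large degree on such a scheme as a sum of points of smaller degree. This combines Bloch's device of embedding a one-cycle regularly \cite[App.]{EW16}, a moving argument in the style of \cite{GLL13}, and Deligne's use of the Weil bounds on a curve of controlled complexity through a given point \cite{Del12}, \cite{EK12}.

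For part 2), we show in Section~\ref{sec.char} that every homomorphism from $h_0(U)$ to $\Z_p$ vanishes on $T(U)$. The proof is completed in Section~\ref{sec.proof}.

In Section~\ref{sec.app} we apply the theorem to the Somekawa $K$-groups of semi-abelian varieties, and we remove the prime-to-$p$ hypothesis from the finiteness theorem over $K((\pi))$ of \cite[Prop.~9.4]{KEW16}. The last section lists two open problems.

\section{Zero-cycles in a disc}\label{sec.disc}

Throughout, $L$ denotes a finite extension of $K$ and $\sO_L$ its ring of integers. For $x\in U(L)$ we write $[x]\in h_0(U)$ for the push-forward of the fundamental class of $\Spec L$.

For an abelian group $M$, let $M'$ be the sum of all subgroups of $pM$ which are divisible by every prime $\ell\ne p$. The formation of $M'$ is functorial, and $M/\ell=(M/M')/\ell$ for every prime $\ell$, including $p$. We put
\[
\bar h_0(U)=h_0(U)/h_0(U)'.
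\]
Our first aim, reached in Theorem~\ref{thm.fg}, is to show that this group is finitely generated.

\subsection{Gluing line bundles}

Let $C$ be a smooth curve over $L$ with smooth compactification $\bar C$, and let $S=\bar C\setminus C$. Let $\Delta\subset\bar C^{\rm an}$ be an affinoid subdomain, identified with the closed unit disc by a coordinate $\zeta$. We assume that $\Delta\cap S$ is either empty or the point $\zeta=0$. Put
\[
\Lambda=p^2\zeta^{-1}\sO_L\langle\zeta^{-1}\rangle .
\]

\begin{lem}\label{lem.glue}
There is a homomorphism $\psi\colon 1+\Lambda\to h_0(C)$ with the following property. Let $a_i\in p^2\sO_L$ and $n_i\in\Z$ satisfy $\sum n_i=0$. If $\Delta$ meets $S$, assume also that $a_i\ne0$ and $\prod a_i^{n_i}=1$. Then
\[
\psi\Big(\prod(1-a_i/\zeta)^{n_i}\Big)=\sum n_i[a_i].
\]
If all $a_i$ lie in $p^3\sO_L$, this class belongs to $h_0(C)'$.
\end{lem}

\begin{proof}
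The group $h_0(C)$ classifies line bundles on $\bar C$ with a trivialization along $S$ \cite[Thm.~3.1]{SV96}. Let $\Delta^+\subset\bar C^{\rm an}$ be the complement of the residue disc $\{|\zeta|<1\}$. Then $\Delta$ and $\Delta^+$ form an admissible covering. Their intersection is the circle $|\zeta|=1$, which does not meet $S$. A unit on this circle glues the trivial bundles on $\Delta$ and $\Delta^+$ to a line bundle trivialized along $S$. It is algebraic by rigid GAGA. This defines $\psi$, up to a choice of sign.

Put $u=\prod(1-a_i/\zeta)^{n_i}=\prod(\zeta-a_i)^{n_i}$. The bundle $\sO(\sum n_ia_i)$ has the basis $1$ on $\Delta^+$ and the basis $u^{-1}$ on $\Delta$. If $\Delta$ meets $S$, then $u(0)=1$. So these bases induce the canonical trivialization along $S$, which gives the formula.

Finally, the logarithm identifies $1+\Lambda$ with the $\Z_p$-module $\Lambda$ and $1+p\Lambda$ with $p\Lambda$. Hence $\psi(1+p\Lambda)\subset h_0(C)'$.
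\end{proof}

\begin{cor}\label{cor.const}
The map $U(L)\to\bar h_0(U)$, $x\mapsto[x]$, is locally constant.
\end{cor}

\begin{proof}
Suitably scaled \'etale coordinates $z$ on $U_L$ identify a neighborhood of $x$ with the closed unit polydisc centered at $z(x)=0$. Given $x'$ in it with $z(x')\in p^3\sO_L^d$, apply Lemma~\ref{lem.glue} to the inverse image of the line through $z(x)$ and $z(x')$.
\end{proof}

\subsection{Standard algebras}

We call an $A$-algebra \emph{standard} if it has the form
\[
B=A[z_1,\dots,z_d,y_1,\dots,y_m]/(f_1,\dots,f_m)
\]
and $\det(\partial f/\partial y)$ divides $p^c$ in $B$ for some $c\ge0$. An \emph{integral point} of an $A$-scheme is an $\sO_L$-point for some $L$. We need the following form of Newton's lemma, which goes back to Tougeron.

\begin{lem}\label{lem.newton}
Let $R$ be a flat $A$-algebra and let $t=(z,y)\in R^{d+m}$ satisfy $f(t)\equiv0 \bmod p^{2c+1}$. There exist an \'etale $R$-algebra $R'$ with $R'/p=R/p$ and a solution $t'=(z,y')$ of $f=0$ in $R'$ with the following property. Every $\varphi\colon R\to\sO_L$ with $f(\varphi(t))=0$ extends to $R'$, and the extension sends $t'$ to $\varphi(t)$.
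\end{lem}

\begin{proof}
Let $J=(\partial f/\partial y)(t)$ and $f(t)=p^{2c+1}b$. After inverting an element of $1+pR$, there is a matrix $J'$ with $JJ'=p^c$. Put $y'=y+p^{c+1}J'u$, where $u$ is a vector of $m$ variables. Then
\[
f(z,y')=p^{2c+1}\big(b+u+pQ(u)\big),\qquad Q(0)=0.
\]
Let $R'$ be $R[u]/(b+u+pQ(u))$ with the Jacobian determinant inverted. If $f(\varphi(t))=0$, then $\varphi(b)=0$, and we extend $\varphi$ by $u\mapsto0$.
\end{proof}

\begin{prop}\label{prop.bounded}
There are finitely many standard algebras $B$ and morphisms $\Spec B[1/p]\to U$ such that $\bar h_0(U)$ is generated by the classes of their integral points.
\end{prop}

\begin{proof}
Write $U=X\setminus D$, with $X$ smooth projective and $D$ a simple normal crossings divisor. Cover $X$ by finitely many affine opens $V=\Spec K[z,y]/(f)$ on which $\det(\partial f/\partial y)$ is invertible and $D$ is given by $z_1\cdots z_r=0$. As $X$ is proper, $X(\bar K)$ is bounded \cite[1.1]{BLR90}. After scaling the coordinates and the equations by powers of $p$, we may therefore assume that the algebras $A[z,y]/(f)$ are standard and that every point of $X(\bar K)$ has integral coordinates in one of the charts.

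Fix a chart and put $\varepsilon=p^{2c+1}$. Let $x\in(U\cap V)(L)$ have integral coordinates. Apply Lemma~\ref{lem.newton} to the ring of power-bounded functions on the polydisc $|z-z(x)|\le|\varepsilon|$, which is henselian along $p$. It shows that $z$ has a section through $x$ over this polydisc, with integral coordinates.

Suppose that $|z_1(x)|<|\varepsilon p^4|$ and $r\ge1$. Fixing $z_2,\dots,z_d$, we obtain a curve containing a disc with coordinate $\zeta=z_1/\varepsilon$, which meets $D$ only at $\zeta=0$. Put $a=\zeta(x)$ and choose $j$ with $|p^4|\le|a/p^j|<|p^3|$. By Lemma~\ref{lem.glue},
\[
[a]=[a/p^j]+j\big([p^4]-[p^3]\big)\quad\text{in }\bar h_0(U).
\]
The points on the right have integral coordinates and satisfy $|z_1|\ge|\varepsilon p^4|$. We repeat this for $z_2,\dots,z_r$. It expresses $[x]$ through integral points of the standard algebra
\[
A[z,y,w_1,\dots,w_r]/(f,\ z_1w_1-\varepsilon p^4,\dots,z_rw_r-\varepsilon p^4),
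\]
whose generic fiber is $U\cap V$.
\end{proof}

\section{Lifting integral points to a regular scheme}\label{sec.lift}

\begin{thm}\label{thm.lift}
Let $B$ be a standard $\Z_p$-algebra. There exist a regular affine scheme $W$, flat and of finite type over $\Z_p$, and a morphism $W\to\Spec B$ which is surjective on $\sO_L$-points for every finite extension $L/\Q_p$.
\end{thm}

\begin{proof}
Let $I$ be the set of pairs $i=(L_i,x_i)$, where $L_i\subset\bar\Q_p$ is finite over $\Q_p$ and $x_i$ is an $\sO_{L_i}$-point of $B$. Call a subset of $I$ \emph{liftable} if all its points lift to a single regular affine $W\to\Spec B$, flat and of finite type over $\Z_p$. Finite unions of liftable sets are liftable. If $I$ were not liftable, some ultrafilter on $I$ would contain no liftable set. So we fix an ultrafilter and look for a liftable member.

Let $k_i$ be the residue field of $L_i$ and let $\fS_i$ be the ring of power series in $s$ over the Witt vectors of $k_i$. Sending $s$ to a uniformizer gives $\sO_{L_i}=\fS_i/(E_i)$, where $E_i$ is not in the square of the maximal ideal. Lift the coordinates of $x_i$ to a vector $t_i$ over $\fS_i$. Then $f(t_i)=E_ih_i$ for some vector $h_i$.

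Let $\fS$ be the ultraproduct of the $\fS_i$. It has no $p$-torsion. The ring $\fS/p$ is the ultraproduct of the rings $k_i[[s]]$, so it is a valuation ring. By Theorem~\ref{thm.res} and the valuative criterion of properness, each finitely generated subring of $\fS/p$ is contained in a smooth $\F_p$-subalgebra.

Put $N=2c+1$. A flat $\Z/p^N$-algebra whose reduction modulo $p$ is a filtered colimit of smooth algebras is itself such a colimit \cite[Tag~07CM]{Stacks}. Hence the homomorphism
\[
(\Z/p^N)[t,E,h]/(f(t)-Eh)\to\fS/p^N
\]
defined by the $(t_i,E_i,h_i)$ factors through a smooth $\Z/p^N$-algebra. The latter is of the form $R_0/p^N$ with $R_0$ smooth over $\Z_p$ \cite[Tag~07M8]{Stacks}. By finite presentation, there is a member $I'$ of the ultrafilter such that for $i\in I'$ we have a map $R_0/p^N\to\fS_i/p^N$ sending $(t,E)$ to $(t_i,E_i)$. By smoothness it lifts to a map $R_0\to\fS_i$.

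Choose lifts $\tilde t,\tilde E$ in $R_0$. Let $R=R_0[t^*,E^*]$ be a polynomial ring, and put $t=\tilde t+p^Nt^*$ and $E=\tilde E+p^NE^*$. Then $f(t)\in(E,p^N)R$. For $i\in I'$, a suitable choice of the values of the new variables gives a homomorphism
\[
\varphi_i\colon R\to\fS_i,\qquad \varphi_i(t)=t_i,\quad\varphi_i(E)=E_i.
\]
Let $\mathfrak n$ be the inverse image of the maximal ideal of $\fS_i$. Then $E\notin\mathfrak n^2R_{\mathfrak n}$, so $R/E$ is regular at $\mathfrak n$.

The regular locus of $\Spec R/E$ is open. Cover it by finitely many connected affine opens, discard those of characteristic $p$, and let $\Spec R_1$ be the disjoint union of the others. The ring $R_1$ is regular and flat over $\Z_p$, and $f(t)\equiv0\bmod p^N$ in $R_1$. Each $i\in I'$ gives a map $R_1\to\sO_{L_i}$ sending $t$ to $x_i$. Lemma~\ref{lem.newton} now provides an \'etale $R_1$-algebra which is a $B$-algebra and to which all these $x_i$ lift. Thus $I'$ is liftable.
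\end{proof}

\begin{rmk}\label{rmk.nores}
If $\dim B[1/p]\le2$, Theorem~\ref{thm.lift} follows from Cossart--Piltant \cite{CP19}, who resolve the flat closure of $\Spec B[1/p]$ without changing its regular locus. If $U$ is the generic fiber of a regular proper $A$-scheme, the affine opens of that scheme can replace the schemes $W$ in Section~\ref{sec.proof}. In these two cases Theorem~\ref{thm.main} does not depend on Theorem~\ref{thm.res}.
\end{rmk}

\section{Moving one-cycles to small degree}\label{sec.move}

\begin{thm}\label{thm.move}
Let $W$ be a regular affine scheme, flat and of finite type over $A$. There are finitely many finite extensions $L_j/K$ and compact subsets $\Omega_j\subset W(L_j)$ such that the subgroup of $h_0(W_K)$ generated by the classes of the points of the $\Omega_j$ contains the class of every integral point of $W$.
\end{thm}

\subsection{Good points}

We may assume that $W$ is connected, of relative dimension $d\ge1$. Embed it as a dense open subscheme of a normal projective $A$-scheme $\bar W$. Let $Y$ be the reduced special fiber of $\bar W$ and let $\partial=\bar W_K\setminus W_K$.

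Over every sufficiently large finite extension of $k$ there is a linear projection $Y\to\PP^d$ which is finite and generically \'etale on each component. By pull-back and push-forward, it suffices to prove the theorem over two unramified extensions of $K$ of coprime degrees. So we may assume that the projection is defined over $k$. It lifts to a finite morphism
\[
\rho\colon\bar W\to\PP^d_A.
\]
Choose a form $G\in A[T_0,\dots,T_d]$ with nonzero reduction such that
\begin{itemize}
\item $G$ is divisible by $T_0$ and vanishes on $\rho(\partial)$;
\item over the open set $G\ne0$ of $\PP^d_k$, the scheme $Y$ is \'etale and is a Cartier divisor of $\bar W$.
\end{itemize}
This is possible because $\bar W$ is regular in codimension one.

We call a closed point of $\bar W_K$ \emph{good} if $G$ does not vanish at its specialization. Good points lie in $W_K$. For each $L$, the $L$-points with good image form a compact subset of $W(L)$. As $K$ has only finitely many extensions of a given degree, Theorem~\ref{thm.move} follows by induction from the next two propositions.

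\begin{prop}\label{prop.good}
The class in $h_0(W_K)$ of an integral point of $W$ is a $\Z$-linear combination of classes of good points.
\end{prop}

\begin{prop}\label{prop.sqrt}
There is a constant $c_0$ such that, for all large $n$, the class in $h_0(W_K)$ of a good point of degree $n$ is a $\Z$-linear combination of classes of good points of degree at most $c_0\sqrt n$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop.good}]
Let $x\in W(\sO_L)$ and write $\sO_L=A[\theta]$. Then $(x,\theta)$ embeds $Z=\Spec\sO_L$ in $\bar W\times\PP^1$ as a regular closed subscheme of codimension $d+1$, contained in the regular locus. Let $z$ be its closed point.

Choose successively $d$ hypersurfaces of large degree containing $Z$. We require their equations to be linearly independent in $\sI_Z/\fm_z\sI_Z$. We also require each of them to miss finitely many prescribed closed points other than $z$. In this way we can arrange that their intersection is regular of dimension two at $z$, that its special fiber has dimension one, and that $G$ has only finitely many zeros on this special fiber. Let $\sC$ be the normalization of the component through $z$. It is a flat projective curve over $A$ on which $Z$ is a Cartier divisor.

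Let $\Sigma\subset\sC_k$ be a finite set containing the zeros of $G$ and meeting every component. Let $S\subset\sC$ be the inverse image of the closure of $\partial$. It is finite over $A$ and disjoint from $Z$, and its closed points lie in $\Sigma$. For a sufficiently ample $\sL$, there are sections $b$ of $\sL$ and $a$ of $\sL(Z)$ which vanish nowhere on $\Sigma$ and agree on $S$. The rational function $a/b$ is equal to $1$ on $S$. Hence $[x]$ is the class of the zeros of $a$ minus the zeros of $b$ on $\sC_K$. All these zeros map to good points.
\end{proof}

\subsection{Divisors on curves over finite fields}

\begin{lem}\label{lem.weil}
There is an absolute constant $\kappa$ with the following property. Let $\Gamma$ be a smooth projective geometrically connected curve of genus $g$ over $\F_Q$. Let $\fm$ be a nonzero effective divisor and let $h\ge\max(\kappa,2g+\deg\fm)$. Then every class of degree $\delta>8h$ in the ray class group $\Cl$ modulo $\fm$ is a sum of distinct closed points outside $\fm$, each of degree at most $\kappa\sqrt\delta$.
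\end{lem}

\begin{proof}
The subgroup $\Cl^0$ of classes of degree zero has order at most
\[
(1+\sqrt Q)^{2g}Q^{\deg\fm}\le Q^{2h}.
\]
Let $\xi$ be a character of finite order of $\Cl$ which is nontrivial on $\Cl^0$. By Weil's theorem, its $L$-function, with the factors at $\fm$ omitted, is a polynomial of degree at most $h$ whose reciprocal roots have absolute value at most $\sqrt Q$. So the sum of $\xi$ over the closed points of degree $r$ outside $\fm$ is $O(hQ^{r/2}/r)$. The number of these points is $Q^r/r+O(hQ^{r/2}/r)$. The implied constants are absolute. Thus, for $r\ge r_0=O(\log h)$, such points exist and the mean of $\xi$ over them has absolute value at most $Q^{-r/4}$.

For $\kappa$ large we have $r_0\le\sqrt\delta$. Write $\delta=r_1+\dots+r_s$ with distinct integers $r_0\le r_i\le\kappa\sqrt\delta$, by taking consecutive integers and adding the remainder to the last one. Choose independent, uniformly distributed points $P_i$ of degree $r_i$ outside $\fm$. By Fourier inversion on $\Cl^0$, the probability that $\sum P_i$ lies in the given class is at least
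\[
\big(1-|\Cl^0|\,Q^{-\delta/4}\big)/|\Cl^0|>0.
\]
The $P_i$ are distinct because their degrees are.
\end{proof}

\subsection{Proof of Proposition~\ref{prop.sqrt}}

All constants below depend only on $\bar W$, $\rho$ and $G$. Let $x$ be a good point of degree $n$. Write $\sO_{K(x)}=A[\theta]$ and let $\mu\in A[t]$ be the minimal polynomial of $\theta$.

\smallskip\noindent\emph{Step 1: a curve through $x$.}
Write $\rho(x)=(1:P_1(\theta):\dots:P_d(\theta))$ with $P_j\in A[t]$ of degree less than $n$, and then replace $P_1$ with $P_1+\mu$. Now $\phi=(1:P_1:\dots:P_d)$ is a morphism $\PP^1_A\to\PP^d_A$ with $\phi^*\sO(1)=\sO(n)$. Put
\[
\sC=\bar W\times_{\PP^d_A}\PP^1_A,\qquad H=\phi^*G.
\]
The scheme $\sC$ is finite over $\PP^1_A$, and we write $\sO(N)$ also for the pull-back of this sheaf from $\PP^1_A$. The pair $(x,\theta)$ embeds $Z=\Spec\sO_{K(x)}$ in $\sC$. The form $H$ has degree $O(n)$ and vanishes nowhere on $Z$. In particular its reduction is nonzero.

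Let $\sI\subset\sO_\sC$ be the ideal of the inverse image of $Y$. Where $H\ne0$, it is locally principal and defines a curve $\Gamma^\circ$ which is \'etale over $\PP^1_k$. Since $\sC$ is locally cut out by $d$ equations in $\bar W\times\PP^1$, it follows that $\sC$ is regular of dimension two at the closed points of $\Gamma^\circ$. For the same reason $\sC_K$ has pure dimension one. Let $\Gamma$ be the smooth compactification of $\Gamma^\circ$, and let $\bar Z$ be the divisor cut out on $\Gamma$ by the Cartier divisor $Z$. Its degree is at most $n$.

\smallskip\noindent\emph{Step 2: the conductor.}
On each standard affine chart of $\PP^d_k$, write the diagonal idempotent of the \'etale algebra $\sO_Y[1/G]$ as $G^{-c_1}\sum\alpha_i\otimes\beta_i$ with $\alpha_i,\beta_i\in\sO_Y$. The identity
\[
G^{c_1}y=\sum\Tr(\alpha_iy)\beta_i
\]
holds in this algebra after any base change. Let $\mathfrak D$ be the different of $\Gamma/\PP^1_k$. Applying the identity to local sections $y$ of $\mathfrak D^{-1}$, we find that, locally on $\PP^1_k$,
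\begin{equation}\label{eq.cond}
H^{c_1}\sO_\Gamma\subset H^{c_1}\mathfrak D^{-1}\subset{\rm im}(\sO_\sC\to\sO_\Gamma).
\end{equation}
In particular $\deg\mathfrak D=O(n)$. The degree of $\Gamma$ over $\PP^1_k$ is bounded. So each component of $\Gamma$ has genus $O(n)$ and a field of constants of bounded degree over $k$. Let $\fm$ be the divisor of $H^{c_1+1}$ on $\Gamma$. It has degree $O(n)$.

\smallskip\noindent\emph{Step 3: a vanishing statement.}
Let $\sK$ be the kernel of
\begin{equation}\label{eq.three}
\sO_\sC\to\sO_\Gamma\oplus\sO_Z\oplus\sO_\sC/(H).
\end{equation}
The direct image under $\rho$ of the ideal of $Y$ is a quotient of a sum of copies of $\sO(-c_2)$, for some $c_2$. Hence the direct image of $\mu H\sI$ on $\PP^1_A$ is a quotient of a sum of copies of $\sO(-c_2n-n-\deg H)$. The ideal $\sK$ contains $\mu H\sI$, and the quotient is supported on $\{\mu H=0\}$, which is finite over $A$. As $H^1(\PP^1_A,-)$ is right exact on coherent sheaves, there is a constant $c_3$ with
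\begin{equation}\label{eq.van}
H^1(\sC,\sK(N))=0\qquad\text{for }N\ge c_3n.
\end{equation}

\smallskip\noindent\emph{Step 4: the relation.}
Choose a monic $F\in A[t]$ of degree $O(\log n)$ whose reduction is irreducible and prime to that of $H$. Fix a large constant $c_4\ge c_3$. Let $b\in H^0(\sC,\sO(N))$ be a power of the homogenization of $F$, with $c_4n\le N\le2c_4n$. It vanishes nowhere on $\{H=0\}$. Its zeros on $\sC_K$ map to good points of degree $O(\log n)$.

Let $\bar b$ be the restriction of $b$ to $\Gamma$. On each component of $\Gamma$, the degree of $\Div(\bar b)-\bar Z$ over the field of constants is at least $N-n$ and is $O(n)$. By Step 2, Lemma~\ref{lem.weil} applies once $c_4$ is large. It gives a reduced effective divisor $E$ on $\Gamma^\circ$, all of whose points have degree $O(\sqrt n)$ over $k$, and a function $u\equiv1\bmod\fm$, such that
\[
\bar a=u\bar b\in H^0(\Gamma,\sO(N))\quad\text{has divisor}\quad\bar Z+E.
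\]

The triple $(\bar a,0,b)$ lies locally in the image of \eqref{eq.three}, twisted by $\sO(N)$. Along $\{H=0\}$ this holds by \eqref{eq.cond}, because $\bar a-\bar b$ is divisible by $H^{c_1+1}$. At the closed point of $Z$ it holds because $\bar a$ vanishes on $\bar Z$. At the other closed points it is clear. By \eqref{eq.van}, the triple comes from a section $a\in H^0(\sC,\sO(N))$.

The divisor of $a$ is $Z+Z'$, where $Z'$ is finite over $A$, is disjoint from $\{H=0\}$, and cuts out $E$ on $\Gamma^\circ$. At a point $y$ of $E$, local equations of $Z'$ and of $\Gamma^\circ$ form a regular system of parameters of $\sC$. So the component of $Z'$ through $y$ is the spectrum of a discrete valuation ring with residue field $k(y)$. Its ramification index over $A$ is the multiplicity of a component of $\bar W_k$, hence is bounded. Thus $Z'_K$ maps to good points of degree $O(\sqrt n)$.

The function $a/b$ on $\sC_K$ is equal to $1$ on $\{H=0\}$, which contains the inverse image of $\partial$. Therefore the image of its divisor vanishes in $h_0(W_K)$. This is the required expression for $[x]$. \qed

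\section{Homomorphisms to $\Z_p$}\label{sec.char}

The next theorem is independent of Sections~\ref{sec.lift} and~\ref{sec.move}.

\begin{thm}\label{thm.char}
Let $U/K$ be smooth and geometrically connected. Every homomorphism $\chi\colon h_0(U)^0\to\Z_p$ vanishes on $T(U)$.
\end{thm}

As $\Z_p$ is torsion free, we may replace $K$ with a finite extension and $\chi$ with its composite with the push-forward. We do so freely. Let $d=\dim U\ge1$.

\subsection{The projective case}

Let $U=X$ be projective. Let $C\to X$ be a morphism from a smooth connected projective curve with a rational point and with Jacobian $J$. The restriction of $\chi$ to the compact Lie group $J(K)$ is continuous, because the subgroups $p^rJ(K)$ are open. So there is a unique $\omega_C\in H^0(C,\Omega^1)$ with
\begin{equation}\label{eq.omega}
\chi|_{J(K)}=\Tr_{K/\Q_p}\langle\omega_C,\log(\cdot)\rangle.
\end{equation}
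We shall show that these forms come from a form on $X$.

Choose a finite morphism $\rho\colon X\to\PP^d$. We may assume that it is \'etale over the origin of $\Aff^d$, with fiber $x_1,\dots,x_m\in X(K)$. After scaling the coordinates, $\rho$ has sections $s_i$ through the $x_i$ over the closed polydisc of radius $|p|^{-3}$. For $z\in A^d$ put
\[
f_i(z)=\chi\big([s_i(z)]-[x_i]\big).
\]

\begin{lem}\label{lem.an}
The functions $f_i\colon A^d\to\Z_p$ are locally $\Q_p$-analytic.
\end{lem}

\begin{proof}
Let $z,v\in A^d$ with $v$ primitive. Apply Lemma~\ref{lem.glue} to the inverse image of the line $z+tv$, and to the disc in it given by $s_i$, with coordinate $\zeta=p^3t$. The additive map $\chi\circ\psi\circ\exp\colon\Lambda\to\Z_p$ is automatically $p$-adically continuous, hence $\Z_p$-linear. We have
\[
\log(1-p^3t/\zeta)=-\sum_{j\ge1}\frac{p^{3j}}{j}\,t^j\zeta^{-j},\qquad \frac{p^{3j}}j\in p^{j+2}\Z_p.
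\]
So there are $\Z_p$-linear maps $\ell_j\colon A\to\Z_p$ with
\[
f_i(z+tv)-f_i(z)=\sum_{j\ge1}p^j\ell_j(t^j)\qquad(t\in A).
\]
Choose $\Z_p$-linear coordinates on $A^d$. The formula shows that the $j$-th finite difference of $f_i$ in any coordinate is everywhere divisible by $p^j$. Hence the Mahler coefficient of $f_i$ with multi-index $(j_\nu)$ is divisible by $p^{\max j_\nu}$. These coefficients decay exponentially in $\sum j_\nu$, which is Amice's criterion for local analyticity \cite[III.1.3]{Laz65}.
\end{proof}

Let $\beta_i(z)\colon K^d\to K$ be the $K$-linear form with $\Tr_{K/\Q_p}\circ\beta_i(z)=df_i(z)$. For a regular function $h$ on $\rho^{-1}(\Aff^d)$, put
\[
\gamma_h=\sum_i(h\circ s_i)\,\beta_i=\sum_jb_j\,dz_j.
\]

\begin{lem}\label{lem.poly}
Near the origin, the $b_j$ are polynomials in $z$ with coefficients in $K$.
\end{lem}

\begin{proof}
Consider a line $z+tv$ with $z\in A^d$, and let $C$ be the normalization of its inverse image. Each component of $C$ contains one of the rational points $s_i(z)$. By \eqref{eq.omega}, the restriction of $\beta_i$ to the line is $s_i^*\omega_C$. So the restriction of $\gamma_h$ is the trace of $h\,\omega_C$. This is a polynomial times $dt$, of degree at most an integer $e$ depending only on $h$.

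By Lemma~\ref{lem.an}, near the origin the $b_j$ are power series in the variables $\sigma(z_l)$, where $\sigma$ runs over the $\Q_p$-embeddings $K\to\bar K$. Let $\partial_{\sigma,l}$ be the corresponding derivations. The previous paragraph gives, for all $v\in K^d$,
\[
\sum_{j,l}v_j\,\sigma(v_l)\,\partial_{\sigma,l}b_j=0\quad(\sigma\ne{\rm id}),\qquad
\sum_jv_j\Big(\sum_lv_l\partial_{{\rm id},l}\Big)^{e+1}b_j=0.
\]
The tuples $(\sigma v)_\sigma$ are Zariski dense. So the first equations say that the $b_j$ are power series in $z$ alone.

Write $\partial_l=\partial_{{\rm id},l}$. Consider the $K[\partial]$-submodule of $K[\partial]^d$ generated by the vectors $(v\cdot\partial)^{e+1}v$. For $\xi\in\bar K^d\setminus\{0\}$, the vectors $v$ with $v\cdot\xi\ne0$ span $\bar K^d$. So the quotient by this submodule is supported at the origin. By the second equations, all derivatives of the $b_j$ of sufficiently high order vanish.
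\end{proof}

Choose $h_1,\dots,h_m$ such that the matrix $(h_\nu(x_i))$ is invertible. By Lemma~\ref{lem.poly} and the nondegeneracy of the trace, there is a rational one-form $\eta$ on $X$ with $\Tr_\rho(h_\nu\eta)=\gamma_{h_\nu}$ for all $\nu$. Then $s_i^*\eta=\beta_i$ near the origin. It follows that $\eta|_C=\omega_C$ for every smooth connected curve $C\subset X$ having a rational point close enough to $x_1$.

Such curves are Zariski dense among the linear sections of $X$ of dimension one. A pole of $\eta$ would give a pole on a general linear section. So $\eta$ is regular, and it is the pull-back of an invariant form on $\Alb_X$. By Bertini's theorem \cite{AK79}, every zero-cycle is supported on a smooth connected curve through $x_1$. From \eqref{eq.omega} we conclude that
\[
\chi=\Tr_{K/\Q_p}\langle\eta,\log\circ\,\alb\rangle.
\]
This proves Theorem~\ref{thm.char} for projective varieties.

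\subsection{The boundary}

Write $U=X\setminus D$ with $X$ smooth projective and $D=\sum D_i$ a simple normal crossings divisor. We may assume that each $D_i$ has a rational point in the smooth locus $D^\sm$ of $D$.

For a smooth variety $V$ put $H(V)=\Hom(\Z,M(V)(1)[1])$, in Voevodsky's category of motives \cite{Voe00}. This is a direct summand of $h_0(V\times\mathbb G_m)$. It is generated by the images of the groups $K(y)^\times$, for $y$ a closed point of $V$. Since $\Hom(\Z,M(V)(c)[i])=0$ for $i>c$, removing a closed subset of codimension at least two does not change $h_0$. So the Gysin triangle gives an exact sequence
\begin{equation}\label{eq.gys}
H(D^\sm)\to h_0(U)\to\CH_0(X)\to0.
\end{equation}
Let $\lambda_y\colon K(y)^\times\to h_0(U)$ be the resulting maps. Let $C\subset X$ be a curve which avoids $D^\sing$ and is not contained in $D$, and let $m_y$ be its intersection multiplicities with $D$. By \cite[Prop.~6.6]{KEW16}, every function $g$ on $C$ which is invertible along $D$ satisfies
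\begin{equation}\label{eq.lambda}
\Div(g)+\sum_{y\in C\cap D}m_y\lambda_y(g(y))=0.
\end{equation}

\begin{lem}\label{lem.norm}
There are homomorphisms $\phi_i\colon K^\times\to\Z_p$ such that $\chi(\lambda_y(u))=\phi_i(N_{K(y)/K}u)$ for all $y\in D_i\cap D^\sm$ and $u\in K(y)^\times$.
\end{lem}

\begin{proof}
We may assume $d\ge2$. We have to show that $\chi$ kills the image of the kernel of the norm $H(D_i\cap D^\sm)\to K^\times$. Finitely many points of $D_i$ lie on a smooth projective geometrically connected curve $\Gamma\subset D_i$. So it suffices to show that the kernel of $H(\Gamma\cap D^\sm)\to K^\times$ has no nonzero homomorphism to $\Z_p$.

By the Gysin triangle, this kernel is an extension of $\ker(SK_1(\Gamma)\to K^\times)$ by a quotient of $\bigoplus_{y\in\Gamma\cap D^\sing}K_2(K(y))$. The first group is the sum of a finite and a divisible group by Saito \cite[Ch.~II, Sec.~5]{Sai85}. So are the groups $K_2(K(y))$, by Moore's theorem \cite[App.]{Mil71}.
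\end{proof}

Let $\Xi$ be the group of divisors supported on $D$ which are algebraically equivalent to zero. By \cite{Ser59}, $\Alb_U$ is an extension of $\Alb_X$ by the torus $S=\Hom(\Xi,\mathbb G_m)$. By \eqref{eq.lambda} and the description of generalized Jacobians, for $y\in D_i$ the point $\alb(\lambda_y(u))\in S(K)$ is
\begin{equation}\label{eq.torus}
\textstyle\sum a_jD_j\mapsto(N_{K(y)/K}u)^{a_i},
\end{equation}
after a suitable choice of sign in the identification of $S$.

Applying \eqref{eq.lambda} to a constant $u\in K^\times$ gives $\sum_i(C\cdot D_i)\phi_i(u)=0$. This holds for general complete intersections $C$ of arbitrary very ample divisors. By the Hodge index theorem, $\sum\phi_i(u)D_i$ lies in $\Xi\otimes\Q_p$. In view of \eqref{eq.torus}, there is then a continuous homomorphism $\phi\colon S(K)\to\Q_p$ with $\phi\circ\alb\circ\lambda_y=\chi\circ\lambda_y$ for all $y$.

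The group $\Alb_U(K)$ is the product of a compact Lie group and a lattice. Hence $\phi$ extends to a continuous homomorphism $\Alb_U(K)\to p^{-r}\Z_p$ for some $r$. By \eqref{eq.gys}, the difference $\chi-\phi\circ\alb$ factors through $\CH_0(X)^0$. By the projective case it vanishes on $T(X)$, which contains the image of $T(U)$. This proves Theorem~\ref{thm.char}. \qed

\section{Proof of Theorem~\ref{thm.main}}\label{sec.proof}

\begin{thm}\label{thm.fg}
For every smooth variety $U/K$, the group $\bar h_0(U)$ is finitely generated.
\end{thm}

\begin{proof}
The group $h_0(U)$ does not change if we regard $U$ as a variety over $\Q_p$, so we take $K=\Q_p$. By Proposition~\ref{prop.bounded} and Theorem~\ref{thm.lift}, there are a regular affine scheme $W$, flat and of finite type over $A$, and a morphism $W_K\to U$, such that the integral points of $W$ generate $\bar h_0(U)$. By Theorem~\ref{thm.move}, finitely many compact sets $\Omega_j\subset W(L_j)$ also generate it. Each of them has finite image by Corollary~\ref{cor.const}.
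\end{proof}

Put $M=h_0(U)$. By Theorem~\ref{thm.fg}, $M/\ell$ is finite for every prime $\ell$. This proves part 1).

For part 2), put $T=T(U)$. As $M/p$ is finite, $\hat M=\varprojlim M/p^r$ is a finitely generated $\Z_p$-module. By Theorem~\ref{thm.char}, the images of $T$ in $\hat M$ and in the finitely generated group $M/M'$ are torsion, hence finite. For every $n$, the map $M\to M/n$ factors through $\hat M\times M/M'$. So the order of the image of $T$ in $M/n$ is bounded independently of $n$.

The kernel of $T/n\to M/n$ is a quotient of the $n$-torsion of $M/T$, which embeds in the finite group $\Alb_U(K)_{\rm tors}$. Thus the order of $T/n$ is bounded. Choose $n$ for which it is maximal. Then $nT=mnT$ for all $m\ge1$. So $nT$ is a divisible subgroup of finite index, and it is a direct summand. \qed

\begin{proof}[Proof of Corollary~\ref{cor.main}]
There is a curve in $X$ whose Jacobian maps onto $\Alb_X$. So the image of $\alb$ is open, and it is the sum of $\Z_p^w$ and a finite group. An extension of a torsion free group by a finite group splits. The decomposition now follows from Theorem~\ref{thm.main}.

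For the last assertion, regard $X$ as a variety over $\Q_p$. As in the proof of Proposition~\ref{prop.bounded}, every point of $X$ is an integral point of one of finitely many standard algebras. Apply Theorems~\ref{thm.lift} and~\ref{thm.move}.
\end{proof}

\section{Special varieties and fields}\label{sec.app}

The first application extends the theorem of Raskind--Spiess \cite{RS00} on Somekawa $K$-groups to all reduction types.

\begin{prop}
Let $G_1,\dots,G_r$ be semi-abelian varieties over $K$, with $r\ge2$. Then $K(K;G_1,\dots,G_r)$ is the direct sum of a finite group and a divisible group.
\end{prop}

\begin{proof}
By Kahn--Yamazaki \cite{KY13}, this group is $\Hom(\Z,G_1\otimes\dots\otimes G_r)$ in the category of effective motives. Put $U=\prod G_i$. The maps $M(G_i)\to G_i$ induce a homomorphism $h_0(U)\to K(K;G_1,\dots,G_r)$, which sends an $L$-point $(g_1,\dots,g_r)$ to the symbol $\{g_1,\dots,g_r\}_{L/K}$. The push-forward of the exterior product of the cycles $[g_i]-[0]$ has the same image, and it lies in $T(U)$ because $r\ge2$. So the group is a quotient of $T(U)$.
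\end{proof}

\begin{prop}
If $X/K$ is smooth, projective and geometrically rationally connected, then $\CH_0(X)^0$ is finite.
\end{prop}

\begin{proof}
This group has finite exponent \cite[Prop.~11]{CT05}, so Theorem~\ref{thm.main} applies.
\end{proof}

\begin{prop}
Let $X$ be a variety over $K((\pi))$. Then $\CH_0(X)/n$ is finite for every $n\ge1$.
\end{prop}

\begin{proof}
By localization, induction on the dimension and resolution of singularities in characteristic zero, we may assume that $X$ is the generic fiber of a regular connected scheme $\mathcal X$, flat and projective over $K[[\pi]]$, whose reduced special fiber $Y$ has simple normal crossings. Then $\CH_0(X)/n$ is a quotient of $\CH_1(\mathcal X)/n$. The residue field has characteristic zero. So the restriction isomorphism \cite[Thm.~1.1]{KEW16} identifies $\CH_1(\mathcal X)/n$, for every $n$, with a cycle group of $Y$ which is a quotient of $h_0(Y^\sm)/n$ \cite[Sec.~7]{KEW16}. This last group is finite by Theorem~\ref{thm.main}.
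\end{proof}

\section{Open problems}

It would be desirable to prove Theorem~\ref{thm.lift} without resolution of singularities. The proof needs only that an ultraproduct of power series rings $k_i[[s]]$, with $k_i$ finite of characteristic $p$, is a filtered colimit of smooth $\F_p$-algebras. An effective proof might also bound the degree of the generators in Corollary~\ref{cor.main}, which our use of an ultrafilter does not.

Theorem~\ref{thm.main} concerns homology in degree zero. We expect that the Suslin homology of $U$ with $\Z/n$-coefficients is finite in every degree. In degree one this would imply that the divisible part of $T(U)$ has finite $n$-torsion.

\end{document}
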